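\documentclass[11pt]{amsart}
\usepackage[a4paper,centering,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Growth and escape, polynomially in the rank]{Growth estimates and escape from subvarieties for untwisted classical groups, polynomially in the rank}
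\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai's conjecture amounts to saying that every generating set of a finite simple group $\Gamma$ expands at a rate polynomial in $1/\log|\Gamma|$. For classical groups, what is at stake is the dependence on the rank. We prove the counterpart of the conjecture over $\mathbb{Q}$, over totally real fields and over function fields. Let $A$ generate a Zariski-dense subgroup of an untwisted classical group of rank $r$ over such a field, of characteristic $0$ or larger than $8r$. Then
\[
|AX|\geq\bigl(1+(2r)^{-C}\bigr)|X|
\]
for every finite set $X$ of cosets of a proper algebraic subgroup, where $C$ is absolute. Moreover, words of length $(2r)^{C}\log(2D)$ escape from every proper subvariety of degree $D$. A polynomial loss in $r$ is unavoidable. The uniform estimates of Breuillard and of Becker and Breuillard hold over more general fields, but give no polynomial control in $r$. We also obtain a growth estimate for all generating sets over finite fields of large degree. The conjecture itself is not settled here.
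\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}
Let $\Gamma$ be a group, and let $A\subseteq\Gamma$ be a finite set with $e\in A=A^{-1}$. We write $A^{k}$ for the set of products of $k$ elements of $A$. When $\Gamma$ is finite and generated by $A$, the least $k$ with $A^{k}=\Gamma$ is the diameter of the corresponding Cayley graph. Its largest value over all such $A$ is denoted by $\mathrm{diam}(\Gamma)$.

\begin{conjecture}[Babai, {\cite[Conj.~1.7]{BS92}}]\label{conj:babai}
There is an absolute constant $C$ such that $\mathrm{diam}(\Gamma)\leq(\log|\Gamma|)^{C}$ for all non-abelian finite simple groups $\Gamma$.
\end{conjecture}

For groups of Lie type of bounded rank $r$, the conjecture is a theorem of Breuillard, Green, and Tao~\cite{BGT11} and of Pyber and Szab\'o~\cite{PS16}, following Helfgott~\cite{Hel08}. Bajpai, Dona, and Helfgott~\cite{BDH} obtained the exponent $408r^{4}$ for untwisted classical groups over fields that are not too small. Halasi, Mar\'oti, Pyber, and Qiao~\cite{HMPQ19} proved the bound $q^{O(r(\log r)^{2})}$ over $\mathbb{F}_{q}$. See~\cite{EMST26} for a recent account. All these bounds are at least exponential in $r$, whereas the conjecture asks for a polynomial in $r$ and $\log q$.

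By~\cite{BSz92}, and up to the value of $C$, Conjecture~\ref{conj:babai} is equivalent to the inequality
\begin{equation}\label{eq:babaiexp}
|AX|\geq\bigl(1+(\log|\Gamma|)^{-C}\bigr)|X|\qquad\text{for all $X\subseteq\Gamma$ with $|X|\leq|\Gamma|/2$.}
\end{equation}
In this form it has a counterpart over infinite fields. There, $A$ is asked to generate a Zariski-dense subgroup, and the rate of expansion should be polynomial in $1/r$ alone.

That a positive rate exists is the subject of a well-known line of work. Eskin, Mozes, and Oh~\cite{EMO05} proved that the growth rate of a given linear group of exponential growth in characteristic $0$ is bounded below independently of $A$. Breuillard and Gelander~\cite{BGe08} did the same for the rate of expansion of a linear group that is not virtually solvable. Breuillard~\cite{Bre08,Bre11} showed, by means of his height gap theorem, that the latter bound depends only on the dimension; see~\cite{CHL} for a second proof of the height gap. Becker and Breuillard~\cite{BB25} extended the result to cosets of algebraic subgroups, and deduced logarithmic bounds for escape from subvarieties. They then applied it to finite simple groups of bounded rank~\cite{BB26}. The constants in these theorems cannot be independent of the dimension~\cite{GH01,SS26}. To our knowledge, no bound polynomial in the dimension has been proved before.

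Our main result supplies one. An \emph{untwisted classical group} of rank $r$ is one of the split groups $\mathrm{SL}_{r+1}$ ($r\geq1$), $\mathrm{Sp}_{2r}$ ($r\geq2$), $\mathrm{SO}_{2r+1}$ ($r\geq3$), $\mathrm{SO}^{+}_{2r}$ ($r\geq4$), in its natural representation.

\begin{mainthm}
Let $G<\mathrm{GL}_{N}$ be an untwisted classical group of rank $r$ over a field $K$, whose characteristic is $0$ or larger than $8r$. Let $A\subseteq G(K)$ be a finite set with $e\in A=A^{-1}$ that generates a Zariski-dense subgroup of $G$. Assume one of the following:
\begin{enumerate}[(i)]
\item $K$ is a totally real number field, of any degree;
\item $K$ has positive characteristic;
\item $K$ has characteristic $0$ and some element of $\langle A\rangle$ has transcendental trace.
\end{enumerate}
Then the following hold, with $C$ an absolute constant.
\begin{enumerate}[(a)]
\item For every proper closed subgroup $H<G(\overline{K})$ and every unit vector $\psi\in\ell^{2}(G(\overline{K})/H)$,
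\[
\max_{a\in A}\|a\psi-\psi\|\geq(2r)^{-C}.
\]
\item For every such $H$ and every finite $X\subseteq G(\overline{K})/H$,
\[
|AX|\geq\bigl(1+(2r)^{-C}\bigr)|X|.
\]
In particular $|A^{k}|\geq(1+(2r)^{-C})^{k}$ for all $k$.
\item If a variety $W\not\supseteq G$ in $\mathrm{Mat}_{N}$ is cut out over $\overline{K}$ by polynomials of degree at most $D$, then $A^{k}\not\subseteq W$ for all $k\geq(2r)^{C}\log(2D)$.
\end{enumerate}
\end{mainthm}

Case (i) covers every generating set of $\mathrm{SL}_{n}(\mathbb{Z})$, of $\mathrm{Sp}_{2n}(\mathbb{Z})$, and of their Zariski-dense subgroups. Part (c) may be compared with~\cite[Cor.~3.3]{BDH}, which needs about $D^{\dim(W)+1}$ steps for $W$ of degree $D$, but is valid over all fields. For instance, an element with distinct eigenvalues is found here in $(2r)^{O(1)}$ steps, against $(2r)^{3r^{2}+3r}$ in~\cite[Prop.~6.2]{BDH}.

Only the value of $C$ can be improved. Let $n\geq5$ be odd, and let $A\subseteq\mathrm{SL}_{n}(\mathbb{Z})$ consist of the identity, the cyclic permutation matrix, the elementary matrix $\mathrm{Id}+E_{12}$, and their inverses. If $X$ is the set of the last $n-2$ coordinate axes, then $|AX|=|X|+2$. Furthermore, the entry in position $(1,\frac{n+3}{2})$ vanishes on $A^{(n-3)/2}$.

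The case of function fields has a consequence for finite groups.

\begin{corollary}\label{co:finite}
Let $G$ be an untwisted classical group of rank $r$, let $q=p^{f}$ with $p>8r$, and let $f^{*}$ be the largest prime power dividing $f$. Every set $A$ of generators of $G(\mathbb{F}_{q})$ with $e\in A=A^{-1}$ satisfies
\[
|A^{k}|\geq\bigl(1+(2r)^{-C}\bigr)^{k}\qquad\text{for all $k\leq(f^{*})^{(2r)^{-C}}$,}
\]
where $C$ is an absolute constant.
\end{corollary}

The range of $k$ here is far too short for a diameter bound. We do not prove Conjecture~\ref{conj:babai}.

\subsection{Overview of the article}
The general plan is that of~\cite{Bre08,BB25}. One finds a short word of large height, and then exploits it at a suitable place of a global field. We need new arguments for both steps, so as to lose only powers of $r$.

Section~\ref{se:heights} produces the word (Theorem~\ref{th:gap}). Over a totally real field, suppose that all short words have small height. At many real places, the generators then almost fix a point of the symmetric space, so they almost preserve a Cartan decomposition. Since $G$ is split, a \emph{fixed proportion} of the matrix entries in the adjoint representation is thereby forced to be small. A Gram determinant then violates the product formula, even though these entries are only polynomially small. This use of a determinant recalls L\"uck's approximation argument~\cite{Luc94}, and the role of total reality recalls Schinzel's bound~\cite{Sch73}.

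In Section~\ref{se:subspaces} we show that no probability measure on the set of proper nonzero subspaces of the Lie algebra is almost invariant (Theorem~\ref{th:measure}). The underlying idea is Furstenberg's~\cite{Fur76}. We use no proximal elements and no ping-pong. Instead, a hyperbolic word forces a typical subspace to be almost preserved by the conjugates of a certain diagonal operator. An identity for the Casimir element, in the spirit of~\cite{Kos65}, shows that such a subspace is almost an ideal. There are exponentially many candidates for the operator, depending on the place, and it is essential that the one identity handles all of them.

Section~\ref{se:growth} contains the proof of the Main Theorem and of Corollary~\ref{co:finite}. Escape follows from growth by the method of zero estimates~\cite{MW81}. The passage to finite fields is a specialization argument similar to the one in~\cite{BGa10}.

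\subsection{Other fields}
Number fields that are not totally real are not covered. A Zariski-dense subgroup of $G(\mathbb{Q}(i))$ may lie in a real form such as $\mathrm{SO}(n,1)$, for which only a proportion of order $1/n$ of the entries is forced to be small. The hypothesis on $K$ is used only in Theorem~\ref{th:gap}, so extending that statement to all number fields would remove it.

\section{Basic tools and preliminaries}

Throughout, $G<\mathrm{GL}(V)$ is an untwisted classical group of rank $r$, with Lie algebra $\g$, in characteristic $0$ or $p>8r$. We put $N=\dim V$ and $d=\dim G$, so that $N\leq d$ and $3r\leq d\leq(2r)^{2}$.

We write $X\lesssim Y$, or $Y\gtrsim X$, if $X\leq d^{C}Y$ for an absolute constant $C$.

\subsection{Untwisted classical groups}\label{se:groups}
Under our assumption on the characteristic, $V$ and $\g$ are absolutely irreducible $G$-modules, the Lie algebra $\g$ is simple, and its Killing form $\kappa$ is non-degenerate; see~\cite{Sel67}. By Burnside's theorem, $G$ spans $\End(V)$, $\Ad(G)$ spans $\End(\g)$, and $\ad(\g)$ generates the algebra $\End(\g)$.

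For a root $\beta$, let $m_{\beta}=\sum_{\alpha}\langle\alpha,\beta^{\vee}\rangle^{2}$, where the sum runs over all roots. This integer is one of $4(r+1)$, $8(r+1)$, $8(r-1)$, $4(2r-1)$, $8(2r-1)$. It is at most $16r$ and is not divisible by $p$.

The group $G$ acts on $\End(\g)$ by $R(g)\omega=\Ad(g)\,\omega\Ad(g)^{-1}$. The span $\mathcal{E}$ of $R(G)$ is an algebra. It contains the tangent space to $R(G)$ at the identity, hence the operators $D_{x}:\omega\mapsto[\ad x,\omega]$ for $x\in\g$. Therefore it contains the Casimir operator
\[
\mathcal{C}=\sum_{i}D_{x_{i}}D_{x^{i}},
\]
where $(x_{i})$ and $(x^{i})$ are dual bases of $\g$ with respect to $\kappa$. For $y,z\in\g$, let $y\otimes z\in\End(\g)$ be the map $w\mapsto\kappa(z,w)y$.

\begin{lemma}\label{le:casimir}
For all $y,z\in\g$, we have $(2-\mathcal{C})(y\otimes z-z\otimes y)=2\ad[y,z]$.
\end{lemma}

\begin{proof}
By the invariance of $\kappa$,
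\[
\sum_{i}\kappa([x_{i},[x^{i},y]],z)=\sum_{i}\kappa(x_{i},[z,[y,x^{i}]])=\kappa(y,z),
\]
so $\sum_{i}\ad x_{i}\ad x^{i}$ is the identity. Since $D_{x}(y\otimes z)=[x,y]\otimes z+y\otimes[x,z]$, it follows that
\[
(2-\mathcal{C})(y\otimes z)=-2\sum_{i}[x_{i},y]\otimes[x^{i},z].
\]
The right side sends $w$ to $-2\sum_{i}\kappa(x^{i},[z,w])[x_{i},y]=2[y,[z,w]]$. Thus it equals $2\ad y\ad z$, and we antisymmetrize.
\end{proof}

\subsection{Spanning sets}
Let $\tau$ be the representation of $G$ on $V\oplus\g\oplus\End(\g)$. The span of $\tau(G)$ has dimension at most $N^{2}+d^{2}+d^{4}\leq2d^{4}$.

\begin{definition}
A set $B\subseteq G(K)$ is \emph{spanning} if $e\in B=B^{-1}$, $|B|\leq10d^{4}$, and $\tau(B)$ has the same span over $\overline{K}$ as $\tau(G(\overline{K}))$.
\end{definition}

\begin{lemma}\label{le:spanning}
Let $A\subseteq G(K)$ with $e\in A=A^{-1}$, and assume that $\tau(\langle A\rangle)$ has the same span as $\tau(G(\overline{K}))$. Then there is a spanning set $B\subseteq A^{2d^{4}}$ with $|B|\leq4d^{4}+1$. The traces of the elements of $\langle A\rangle$ lie in the field generated by the traces of the elements of $BAB$.
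\end{lemma}

\begin{proof}
The spans of the sets $\tau(A^{j})$ increase strictly until they reach the span of $\tau(\langle A\rangle)$. So we may select a basis from $\tau(A^{2d^{4}})$, and add inverses and $e$.

Let $w_{1}=e,w_{2},\ldots,w_{N^{2}}\in B$ be a basis of $\End(V)$, and let $E$ be the field in the statement. The trace form is non-degenerate, so left multiplication by $a\in A$ has a matrix over $E$ in this basis. Hence every element of $\langle A\rangle$ is an $E$-linear combination of the $w_{i}$, and its trace lies in $E$.
\end{proof}

\subsection{Heights}
Let $F$ be a finite extension either of $\mathbb{Q}$ (the \emph{arithmetic case}), or of $\kk(t)$ with $\kk$ algebraically closed (the \emph{geometric case}). Its places $v$, taken trivial on $\kk$ in the geometric case, carry absolute values $|\cdot|_{v}$ and weights $n_{v}>0$ such that
\[
\sum_{v}n_{v}\log|x|_{v}=0\qquad(x\in F^{\times}).
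\]
We use the usual normalization, under which the sums below do not change when $F$ is enlarged~\cite[Ch.~1]{BG06}. We enlarge $F$ whenever convenient. Put $\eps_{v}=1$ for $v$ archimedean and $\eps_{v}=0$ otherwise. Then $\eps=\sum_{v}n_{v}\eps_{v}$ equals $1$ in the arithmetic case and $0$ in the geometric case.

The \emph{height} of a finite set $S\subseteq F$ is
\[
h(S)=\sum_{v}n_{v}\log\max\bigl(1,\max_{x\in S}|x|_{v}\bigr).
\]
The height of a collection of matrices is the height of the set of their entries. We have $h(S\cup S')\leq h(S)+h(S')$ and $h(1/x)=h(x)$. In the geometric case, $h(x)=0$ if and only if $x\in\kk$.

\begin{lemma}\label{le:linalg}
Let $n\geq2$, and let $\mathcal{M}$ be a set of at most $n$ matrices over $F$, each with at most $n$ rows and columns. Each of the following has height at most $n^{O(1)}(h(\mathcal{M})+\eps)$:
\begin{enumerate}[(a)]
\item a sum of at most $n$ products of at most $n$ members of $\mathcal{M}$;
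\item the set of eigenvalues of a square member;
\item a suitable basis of the kernel of a member, and a suitable solution $Z$ of any solvable system $M_{1}Z=M_{2}$ with $M_{1},M_{2}\in\mathcal{M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the triangle inequality at each place. For (c), Cramer's rule gives entries that are quotients of minors, with a common denominator.
\end{proof}

\begin{definition}
A spanning set $B\subseteq G(F)$ is \emph{admissible} if either
\begin{itemize}
\item we are in the arithmetic case, and $B\subseteq G(K)$ for a totally real subfield $K\subseteq F$; or
\item we are in the geometric case, and the trace of some element of $B$ lies outside $\kk$.
\end{itemize}
\end{definition}

In Sections~\ref{se:heights} and~\ref{se:subspaces} we fix an admissible set $B$, and put
\[
T=\eps+\max_{g\in B^{3}}h(\tr g)>0.
\]
A collection of scalars or matrices is \emph{controlled} if its height is $\lesssim T$. By Lemma~\ref{le:linalg}, the operations listed there preserve this property when they are applied, in parallel, to $\lesssim1$ matrices of size $\lesssim1$. We shall only ever apply them a bounded number of times in succession, so all implied constants stay absolute.

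\section{Estimates for heights}\label{se:heights}

For $g\in G(F)$, let $\lambda_{v}(g)\geq0$ be the logarithm of the largest absolute value at $v$ of an eigenvalue of $\Ad(g)$. Put $\lambda(g)=\sum_{v}n_{v}\lambda_{v}(g)$, so that $\lambda(g^{k})=k\lambda(g)$ for $k\geq1$.

The eigenvalues of $g$ on $V$ are also bounded by $e^{\lambda_{v}(g)}$. Indeed, let $\mu_{1},\ldots,\mu_{N}$ be these eigenvalues in decreasing order of absolute value. Then $\Ad(g)$ has the eigenvalue $\mu_{1}/\mu_{N}$ in the linear and symplectic cases, and $\mu_{1}\mu_{2}$ in the orthogonal cases; here $|\mu_{N}|_{v}\leq1$, and $|\mu_{2}|_{v}\geq1$ in the orthogonal cases. Consequently
\begin{equation}\label{eq:trace}
\max\bigl(|\tr g|_{v},|\tr\Ad(g)|_{v}\bigr)\leq d^{\eps_{v}}e^{\lambda_{v}(g)}.
\end{equation}
The aim of this section is to find a short word for which $\lambda$ is comparable to $T$.

\subsection{A basis of small height}
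Traces do not depend on a basis, so we begin by choosing a good one. Statements of this kind, with unspecified dependence on the dimension, appear in~\cite{Bre11}.

\begin{lemma}\label{le:basis}
There is a basis of $V$ in which $B$ is controlled and in which $\g\subseteq\End(V)$ has a controlled basis. In the latter basis, $\Ad(B)$, the structure constants of $\g$ and the matrix of $\kappa$ are controlled.
\end{lemma}

\begin{proof}
Let $w_{1},\ldots,w_{N^{2}}\in B$ be a basis of $\End(V)$. As $|B^{3}|\lesssim1$, the traces of the elements of $B^{3}$ are controlled. Hence so are the matrices, in the basis $(w_{i})$, of left and right multiplication by the elements of $B$.

The discriminant of the characteristic polynomial of $y=\sum_{i}c_{i}w_{i}$ is a nonzero polynomial of degree less than $N^{2}$ in the $c_{i}$. So $y$ has distinct eigenvalues for some $c_{i}$ taken from $\{0,\ldots,N^{2}\}$ in the arithmetic case, or from $\kk$ in the geometric case. An eigenvalue $\theta$ of $y$ is also an eigenvalue of right multiplication by $y$, so it is controlled. The left ideal $\{x\in\End(V):xy=\theta x\}$ is isomorphic to $V$ as a module. It has a controlled basis, and the matrices of $B$ in that basis are controlled. We transport the basis to $V$.

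If $G=\mathrm{SL}_{N}$, then $\g$ is the space of matrices of trace $0$. Otherwise $\g$ is the image of $x\mapsto x-x^{*}$, where $x^{*}$ is the adjoint for the invariant form, and so it is spanned by the $b-b^{-1}$ with $b\in B$. In both cases $\g$ has a controlled basis. The last assertion follows from Lemma~\ref{le:linalg}.
\end{proof}

\subsection{Almost fixed points}
We shall have bounds for each word separately, on average over the places, and not for all words at once at a given place. The next lemma makes such bounds sufficient. Its second half is a standard convexity argument; compare~\cite{Gro03}.

\begin{lemma}\label{le:fixed}
Let $\langle B\rangle$ act by isometries on a Hadamard manifold $\mathcal{Y}$. Fix $o\in\mathcal{Y}$ and put $\ell(g)=\dist(o,go)$. Let $g_{j}=b_{1}\cdots b_{j}$, where the $b_{i}$ are independent and uniform in $B$. For $k\geq1$, let
\[
\rho=\max_{b\in B}\ell(b)+\frac{1}{k}\sum_{j=0}^{2k}\mathbb{E}\,\ell(g_{j}).
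\]
Then there is $y\in\mathcal{Y}$ with $\dist(y,by)\leq110\rho\sqrt{|B|/k}$ for all $b\in B$.
\end{lemma}

\begin{proof}
We may assume that $\rho>0$. The triangle inequality gives $\mathbb{E}\,\ell(g_{j})\leq\mathbb{E}\,\ell(g_{j+i})+\mathbb{E}\,\ell(g_{i})$. Averaging over $0\leq i<k$, we get $\mathbb{E}\,\ell(g_{j})\leq2\rho$ for $j\leq k$. Hence $\mathbb{P}(\ell(g_{j})>20\rho)\leq\frac{1}{10}$ for $j\leq k$.

Let $\ell^{*}=\max_{j\leq k}\ell(g_{j})$. Suppose that $\ell(g_{j})$ first exceeds $40\rho$ at a time $j\leq k$. With conditional probability at least $\frac{9}{10}$ we have $\ell(g_{j}^{-1}g_{k})\leq20\rho$, and then $\ell(g_{k})>20\rho$. Therefore $\mathbb{P}(\ell^{*}>40\rho)\leq\frac19$. Now restart the walk each time it has moved by more than $40\rho$. As one step has length at most $\rho$, we obtain $\mathbb{P}(\ell^{*}>41m\rho)\leq9^{-m}$ for all integers $m\geq0$. Thus $\mathbb{E}\,\ell(g_{k})^{2}\leq3000\rho^{2}$.

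Let $y_{j}$ be the point minimizing $\Phi_{j}(y)=\mathbb{E}\dist(y,g_{j}o)^{2}$. In non-positive curvature, $\Phi_{j}(y)\geq\Phi_{j}(y_{j})+\dist(y,y_{j})^{2}$ for all $y$~\cite[Prop.~4.4]{Stu03}. Consequently
\[
\Phi_{j+1}(y_{j+1})=\frac{1}{|B|}\sum_{b\in B}\Phi_{j}(b^{-1}y_{j+1})\geq\Phi_{j}(y_{j})+\frac{1}{|B|}\sum_{b\in B}\dist(y_{j+1},by_{j})^{2}.
\]
We sum over $j<k$ and use $\Phi_{k}(y_{k})\leq\Phi_{k}(o)\leq3000\rho^{2}$. For some $j$, we find that $\dist(y_{j+1},by_{j})\leq55\rho\sqrt{|B|/k}$ for all $b\in B$. Since $e\in B$, we may take $y=y_{j}$.
\end{proof}

\subsection{A polynomial height gap}

\begin{theorem}\label{th:gap}
There are $L_{0}\lesssim1$ and $a\in B^{L_{0}}$ such that $T\lesssim\lambda(a)$.
\end{theorem}

\begin{proof}
By~\eqref{eq:trace},
\begin{equation}\label{eq:Tbound}
T\leq\eps(1+\log d)+\max_{g\in B^{3}}\lambda(g).
\end{equation}
This settles the geometric case. In the arithmetic case it suffices to show that $\max\{\lambda(g):g\in B^{2k+1}\}>1$ for some $k\lesssim1$, since an element attaining the maximum will then do. So let $k\geq d^{4}$, and assume that
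\begin{equation}\label{eq:small}
\lambda(g)\leq1\qquad\text{for all $g\in B^{2k+1}$.}
\end{equation}
We shall reach a contradiction once $k$ exceeds a fixed power of $d$. The implied constants below do not depend on $k$.

\subsubsection*{Step 1: almost fixed points at many places}
By~\eqref{eq:Tbound} we have $T\lesssim1$. Use the bases of Lemma~\ref{le:basis}, and let $w_{i}\in B$ be a basis of $\End(V)$. Fix $g\in B^{2k}$. By~\eqref{eq:trace} and~\eqref{eq:small}, each $\tr(g^{\pm1}w_{i})$ has height at most $1+\log d$. Solving for $g^{\pm1}$, we conclude that the matrices $\Ad(g)^{\pm1}$ have height $\lesssim1$.

For an archimedean place $v$, let $\mathcal{Y}_{v}$ be the space of positive definite Hermitian forms on $\g\otimes_{v}\mathbb{C}$. It is a Hadamard manifold, with $\dist(Q,Q')^{2}=\sum_{i}(\log\theta_{i})^{2}$, where the $\theta_{i}$ are the eigenvalues of $Q'$ relative to $Q$. Let $o$ be the form for which our basis of $\g$ is orthonormal, and let $\ell_{v}$ and $\rho_{v}$ be as in Lemma~\ref{le:fixed}. By the previous paragraph, $\sum_{v\mid\infty}n_{v}\ell_{v}(g)\lesssim1$ for each $g\in B^{2k}$. Hence $\sum_{v\mid\infty}n_{v}\rho_{v}\lesssim1$.

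By Markov's inequality, there is a set $\Sigma$ of archimedean places, of total weight at least $\frac12$, on which $\rho_{v}\lesssim1$. Take $k$ to be a large enough power of $d$. Then, for each $v\in\Sigma$, Lemma~\ref{le:fixed} gives a point of $\mathcal{Y}_{v}$ that every $b\in B$ moves by at most
\[
\eta=d^{-16}.
\]

\subsubsection*{Step 2: small entries}
Let $v\in\Sigma$. Its restriction to $K$ is real, so $B$ acts by automorphisms on the split real Lie algebra $\g_{\mathbb{R}}$. Consider the forms $Q_{\theta}(x,y)=-\kappa(x,\theta\bar{y})$, where $\theta$ runs over the Cartan involutions of $\g_{\mathbb{R}}$. They make up a closed, convex, $B$-invariant subset of $\mathcal{Y}_{v}$, namely the symmetric space of $\g_{\mathbb{R}}$. The nearest-point projection onto this subset is equivariant and does not increase distances; see~\cite[Ch.~II.2 and II.10]{BH99}. So there is $\theta$ with $\dist(Q_{\theta},bQ_{\theta})\leq\eta$ for all $b\in B$.

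Let $z=\Ad(b)$. Its adjoint with respect to $Q_{\theta}$ is $z^{*}=\theta z^{-1}\theta$, and the eigenvalues of $z^{*}z$ lie in $[e^{-\eta},e^{\eta}]$. In the operator norm of $Q_{\theta}$ we therefore have $\|z\|\leq2$ and
\[
\|\theta z\theta-z\|=\bigl\|z\bigl((z^{*}z)^{-1}-1\bigr)\bigr\|\leq4\eta.
\]
Choose an orthonormal basis adapted to the Cartan decomposition $\g_{\mathbb{R}}=\mathfrak{k}\oplus\mathfrak{p}$. All entries of $z$ are at most $2$ in absolute value, and those in the two off-diagonal blocks are at most $2\eta$. Because $\g_{\mathbb{R}}$ is split, $\dim\mathfrak{p}-\dim\mathfrak{k}=r$. The number of positions in these two blocks is thus $(d^{2}-r^{2})/2\geq d^{2}/3$.

\subsubsection*{Step 3: the product formula}
Put $M=d^{2}$. Choose $b_{1},\ldots,b_{M}\in B$ such that the $\Ad(b_{i})$ form a basis of $\End(\g)$, and let
\[
\Delta=\det\bigl(\tr\Ad(b_{i}b_{j})\bigr)_{i,j}\in F^{\times}.
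\]
For $v\in\Sigma$, let $Z$ be the $M\times M$ matrix whose $i$-th row lists the entries of $\Ad(b_{i})$ in the basis of Step~2. Then $\Delta=\pm(\det Z)^{2}$. Hadamard's inequality, applied to the columns, gives $|\det Z|\leq(2d)^{M}\eta^{M/3}$. Hence
\[
\log|\Delta|_{v}\leq4M\log d+\tfrac{2}{3}M\log\eta\qquad(v\in\Sigma).
\]
At every other place, \eqref{eq:trace} gives
\[
\log|\Delta|_{v}\leq3\eps_{v}M\log d+M\sum_{i,j}\lambda_{v}(b_{i}b_{j}).
\]
Since $(b_{i}b_{j})^{k}\in B^{2k}$, we have $\lambda(b_{i}b_{j})\leq1/k\leq M^{-2}$ by~\eqref{eq:small}. Summing over all places, we obtain
\[
0=\sum_{v}n_{v}\log|\Delta|_{v}\leq4M\log d+\tfrac13M\log\eta+M=M\bigl(1-\tfrac43\log d\bigr).
\]
This is impossible, as $d\geq3$.
\end{proof}

\section{Estimates for subspaces of the Lie algebra}\label{se:subspaces}

Let $\mathrm{Gr}$ be the set of subspaces of $\g(F)$ other than $0$ and $\g(F)$. The group $G(F)$ acts on it through $\Ad$. This section is devoted to the following result.

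\begin{theorem}\label{th:measure}
Let $B\subseteq G(F)$ be admissible. For every finitely supported probability measure $\mu$ on $\mathrm{Gr}$,
\[
\max_{b\in B}\|b\mu-\mu\|_{1}\gtrsim1.
\]
\end{theorem}

\subsection{The choice of a place}
Let $a\in B^{L_{0}}$ be as in Theorem~\ref{th:gap}. In the bases of Lemma~\ref{le:basis}, it is controlled. Let $\Ad(a)=su$ be the Jordan decomposition, with $s$ semisimple and $u$ unipotent. By Lemma~\ref{le:linalg}, there is a controlled basis $x_{1},\ldots,x_{d}$ of $\g$ made of generalized eigenvectors of $\Ad(a)$. We use this basis from now on. In it, $s=\mathrm{diag}(s_{1},\ldots,s_{d})$, and the matrices $\Ad(B)$, $s^{\pm1}$, $u^{\pm1}$, $\ad x_{i}$ and $\mathcal{C}$ are controlled.

We record two families of linear relations. It is important that they are chosen before the place.

First, let $e_{ij}\in\End(\g)$ be the matrix units. Since $\ad(\g)$ generates $\End(\g)$, there is a basis $\Pi_{1},\ldots,\Pi_{d^{2}}$ of $\End(\g)$ in which each $\Pi_{l}$ is a product of at most $d^{2}$ of the $\ad x_{i}$. We have
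\begin{equation}\label{eq:units}
e_{ij}=\sum_{l}c_{ijl}\Pi_{l}
\end{equation}
with controlled coefficients.

Second, write $e_{ij}=\sum_{b\in B}c'_{ijb}\Ad(b)$ with controlled coefficients, and put $E_{ij}=\sum_{b}c'_{ijb}R(b)$. For $y=\sum_{j}y_{j}x_{j}$ we have $E_{ij}(\ad y)=\ad(e_{ij}y)=y_{j}\ad x_{i}$. The operator $E_{ij}(2-\mathcal{C})$ is controlled and belongs to $\mathcal{E}$, which is spanned by $R(B)$. So there are controlled coefficients $c''_{ijb}$ such that, for all $\omega\in\End(\g)$ and $y\in\g$,
\begin{equation}\label{eq:certificate}
(2-\mathcal{C})\omega=\ad y\quad\Longrightarrow\quad y_{j}\ad x_{i}=\sum_{b\in B}c''_{ijb}R(b)\omega.
\end{equation}

Let $\mathcal{X}\subseteq F$ consist of the $c_{ijl}$, the $c''_{ijb}$, and the entries of $\Ad(B)$, $s^{\pm1}$, $u^{\pm1}$ and the $\ad x_{i}$. In the arithmetic case, include also the numbers $1/m$ for $1\leq m\leq16r$. Put
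\[
\xi_{v}=\eps_{v}+\log\max\bigl(1,\max_{x\in\mathcal{X}}|x|_{v}\bigr).
\]
Then $\sum_{v}n_{v}\xi_{v}\lesssim T\lesssim\sum_{v}n_{v}\lambda_{v}(a)$. Hence there is a place $v$ with
\begin{equation}\label{eq:place}
\gamma:=\lambda_{v}(a)/d>0\qquad\text{and}\qquad\xi:=\xi_{v}\lesssim\gamma.
\end{equation}
We fix this place, and write $|\cdot|$ for $|\cdot|_{v}$. We give $\g(F)$ the maximum norm in the basis $(x_{i})$, and $\End(\g)$ the operator norm. We write $X\prec Y$ if $X\leq\exp(d^{C}\xi)\,Y$ for an absolute constant $C$. Since $\xi\geq\eps_{v}$, this notation absorbs the factors coming from the archimedean triangle inequality.

The set of numbers $\log|s_{i}|$ is symmetric, and contains $0$ and $\lambda_{v}(a)$. So there is $\theta\geq0$, with $\theta+\gamma\leq\lambda_{v}(a)$, such that none of them lies in $(\theta,\theta+\gamma)$. Define $\omega=\mathrm{diag}(\omega_{1},\ldots,\omega_{d})$ by
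\[
\omega_{i}=\begin{cases}1&\text{if $\log|s_{i}|>\theta$,}\\-1&\text{if $\log|s_{i}|<-\theta$,}\\0&\text{otherwise.}\end{cases}
\]
By construction,
\begin{equation}\label{eq:gap}
\omega_{i}\neq\omega_{j}\quad\Longrightarrow\quad\bigl|\log|s_{i}/s_{j}|\bigr|\geq\gamma.
\end{equation}

\begin{lemma}\label{le:y}
There is $y\in\g(F)$ such that $(2-\mathcal{C})\omega=\ad y$ and $1\prec\|y\|$.
\end{lemma}

\begin{proof}
Choose a maximal torus containing the semisimple part $a_{s}$ of $a$. Let $S$ be the set of roots $\alpha$ with $\log|\alpha(a_{s})|>\theta$. It is non-empty and disjoint from $-S$. Take root vectors with $\kappa(e_{\alpha},e_{-\alpha})=1$. Then
\[
\omega=\sum_{\alpha\in S}(e_{\alpha}\otimes e_{-\alpha}-e_{-\alpha}\otimes e_{\alpha}).
\]
By Lemma~\ref{le:casimir}, $(2-\mathcal{C})\omega=\ad y$ with $y=2\sum_{\alpha\in S}t_{\alpha}$, where $t_{\alpha}=[e_{\alpha},e_{-\alpha}]$ is the element of the Cartan subalgebra dual to $\alpha$ under $\kappa$. As $\ad y$ is defined over $F$, so is $y$.

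For a root $\beta$ with coroot $h_{\beta}$, we have $\kappa(h_{\beta},h_{\beta})=m_{\beta}$, whence $t_{\beta}=2h_{\beta}/m_{\beta}$. Since $\beta(t_{\alpha})=\alpha(t_{\beta})$, the operator $\ad y$ has the eigenvalue
\[
\beta(y)=\frac{4l_{\beta}}{m_{\beta}},\qquad\text{where }l_{\beta}=\sum_{\alpha\in S}\langle\alpha,\beta^{\vee}\rangle\in\mathbb{Z}.
\]
The map $\alpha\mapsto\log|\alpha(a_{s})|$ is additive on the root lattice and positive on $S$, so $\sum_{\alpha\in S}\alpha\neq0$. Thus $l_{\beta}\neq0$ for some $\beta$. The integer $l_{\beta}$ lies between $-m_{\beta}/2$ and $m_{\beta}/2$, hence between $-8r$ and $8r$, and so it is nonzero in $F$ as well.

In the geometric case it follows that $|\beta(y)|=1$. In the arithmetic case $1\prec|\beta(y)|$, by the definition of $\mathcal{X}$. Finally, $|\beta(y)|\leq\|\ad y\|\prec\|y\|$.
\end{proof}

\subsection{Almost invariant subspaces}
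For $U\in\mathrm{Gr}$ and $z\in\End(\g)$, we measure the failure of $z$ to preserve $U$ by
\[
\df_{U}(z)=\sup_{0\neq w\in U}\frac{\dist(zw,U)}{\|w\|}.
\]
This is a seminorm in $z$, ultrametric when $v$ is non-archimedean. Directly from the definition,
\begin{align}
\df_{U}(zz')&\leq3^{\eps_{v}}\max\bigl(\|z\|\df_{U}(z'),\,\df_{U}(z)\|z'\|\bigr),\label{eq:leibniz}\\
\df_{U}(R(b)z)&\leq\|\Ad(b)\|\,\|\Ad(b)^{-1}\|\df_{b^{-1}U}(z).\label{eq:conj}
\end{align}

Let $(p_{J})$ be the Pl\"ucker coordinates of $U$, indexed by the subsets $J\subseteq\{1,\ldots,d\}$ of size $\dim U$. Choose $I$ with $|p_{I}|$ maximal, and scale so that $p_{I}=1$. Then $U$ has the basis
\begin{equation}\label{eq:graph}
f_{i}=x_{i}+\sum_{j\notin I}\zeta_{ji}x_{j}\quad(i\in I),\qquad\text{where }\zeta_{ji}=\pm p_{(I\setminus\{i\})\cup\{j\}}\text{ and }|\zeta_{ji}|\leq1.
\end{equation}

\begin{proposition}\label{pr:defect}
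For every $U\in\mathrm{Gr}$ there is $b\in B$ with $1\prec\df_{b^{-1}U}(\omega)$.
\end{proposition}

\begin{proof}
Let $\nu=\max_{b\in B}\df_{b^{-1}U}(\omega)$. By~\eqref{eq:conj}, $\df_{U}(R(b)\omega)\prec\nu$ for all $b\in B$. Apply~\eqref{eq:certificate} to the element $y$ of Lemma~\ref{le:y}, with $j$ chosen so that $|y_{j}|=\|y\|$. We get $\df_{U}(\ad x_{i})\prec\nu$ for all $i$. Using~\eqref{eq:leibniz} at most $d^{2}$ times, we get $\df_{U}(\Pi_{l})\prec\nu$ for all $l$. By~\eqref{eq:units}, $\df_{U}(e_{ji})\prec\nu$ for every matrix unit.

Now take $i\in I$ and $j\notin I$ in~\eqref{eq:graph}. We have $\|f_{i}\|=1$ and $e_{ji}f_{i}=x_{j}$. The linear form $w\mapsto w_{j}-\sum_{i'\in I}\zeta_{ji'}w_{i'}$ vanishes on $U$, takes the value $1$ at $x_{j}$, and has norm at most $d^{\eps_{v}}$. Hence $\df_{U}(e_{ji})\geq d^{-\eps_{v}}$, and so $1\prec\nu$.
\end{proof}

\subsection{Almost invariant measures}
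For an invertible $z\in\End(\g)$ and $U\in\mathrm{Gr}$ with Pl\"ucker vector $p$, put
\[
\sigma(z,U)=\log\frac{\|zp\|}{\|p\|},
\]
using the maximum norm on the exterior power. This is a cocycle: $\sigma(zz',U)=\sigma(z,z'U)+\sigma(z',U)$. Expanding minors, we see that
\begin{equation}\label{eq:sigmabound}
|\sigma(z,U)|\lesssim\eps_{v}+\log\max(\|z\|,\|z^{-1}\|).
\end{equation}
For an integer $L\geq1$, define
\[
\phi_{L}(U)=\sigma(s^{L},U)+\sigma(s^{-L},U).
\]

\begin{lemma}\label{le:drift}
For all $U\in\mathrm{Gr}$ we have $\phi_{L}(U)\geq0$ and $e^{L\gamma}\df_{U}(\omega)\prec e^{\phi_{L}(U)}$.
\end{lemma}

\begin{proof}
Keep the notation of~\eqref{eq:graph}, and let $\ell_{J}=\sum_{i\in J}\log|s_{i}|$. Then
\[
\sigma(s^{\pm L},U)=\max_{J}\bigl(\log|p_{J}|\pm L\ell_{J}\bigr).
\]
Using an arbitrary $J$ in one of the two maxima and $I$ in the other, we obtain
\[
\phi_{L}(U)\geq\log|p_{J}|+L|\ell_{J}-\ell_{I}|.
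\]
The choice $J=I$ gives $\phi_{L}(U)\geq0$. The choice $J=(I\setminus\{i\})\cup\{j\}$, together with~\eqref{eq:gap}, gives $|\zeta_{ji}|\leq e^{\phi_{L}(U)-L\gamma}$ whenever $\omega_{i}\neq\omega_{j}$.

For $w=\sum_{i\in I}w_{i}f_{i}\in U$ we have $|w_{i}|\leq\|w\|$, and
\[
\omega w-\sum_{i\in I}\omega_{i}w_{i}f_{i}=\sum_{i\in I}\sum_{j\notin I}(\omega_{j}-\omega_{i})\zeta_{ji}w_{i}x_{j}.
\]
Hence $\df_{U}(\omega)\leq(2d)^{\eps_{v}}e^{\phi_{L}(U)-L\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:measure}]
Let $\delta=\max_{b\in B}\|b\mu-\mu\|_{1}$, and let $L\geq1$ be an integer to be chosen. The implied constants below do not depend on $L$. By Proposition~\ref{pr:defect} and Lemma~\ref{le:drift}, every $U\in\mathrm{Gr}$ satisfies $\sum_{b\in B}\phi_{L}(b^{-1}U)\geq L\gamma-d^{C}\xi$. Writing $\mu_{b}=b^{-1}\mu$ and integrating, we get
\begin{equation}\label{eq:lower}
\sum_{b\in B}\int\phi_{L}\,d\mu_{b}\geq L\gamma-d^{C}\xi.
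\end{equation}

We now bound the left side from above. Let $z=\Ad(a^{L})=u^{L}s^{L}$. The expansion $u^{\pm L}=\sum_{i<d}\binom{L}{i}(u^{\pm1}-1)^{i}$ shows that $\log\|u^{\pm L}\|\lesssim\xi\log(2L)$. By~\eqref{eq:sigmabound} and the cocycle identity,
\[
\bigl|\phi_{L}(U)-\sigma(z,U)-\sigma(z^{-1},U)\bigr|\lesssim\xi\log(2L).
\]
Moreover $\sigma(z^{-1},U)=-\sigma(z,z^{-1}U)$, so that
\[
\int\bigl(\sigma(z,U)+\sigma(z^{-1},U)\bigr)\,d\mu_{b}(U)=\int\sigma(z,\cdot)\,d(\mu_{b}-a^{-L}\mu_{b}).
\]
Here $|\sigma(z,\cdot)|\lesssim L\xi$ by~\eqref{eq:sigmabound}. Also $\|\mu_{b}-a^{-L}\mu_{b}\|_{1}\leq(LL_{0}+2)\delta\lesssim L\delta$, because $ba^{-L}b^{-1}\in B^{LL_{0}+2}$. Since $|B|\lesssim1$, comparison with~\eqref{eq:lower} yields
\[
L\gamma\lesssim\xi\bigl(\log(2L)+L^{2}\delta\bigr).
\]
By~\eqref{eq:place} we may divide by $\gamma$, and we find that $L\leq d^{C'}(\log(2L)+L^{2}\delta)$ with $C'$ absolute. Choose $L\lesssim1$ such that $d^{C'}\log(2L)\leq L/2$. Then $\delta\geq1/(2d^{C'}L)\gtrsim1$.
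\end{proof}

\section{Growth and escape from subvarieties}\label{se:growth}

We first pass from subspaces to cosets, and from global fields to arbitrary ones.

\begin{theorem}\label{th:growth}
Let $B\subseteq G(K)$ be spanning. Assume that $K$ is a totally real number field, or that the trace of some element of $B$ is transcendental over the prime field. Then, for every proper closed subgroup $H<G(\overline{K})$ and every finitely supported probability measure $\mu$ on $G(\overline{K})/H$,
\[
\max_{b\in B}\|b\mu-\mu\|_{1}\gtrsim1.
\]
In particular, $|BX|\geq(1+d^{-C})|X|$ for all finite $X\subseteq G(\overline{K})/H$, with $C$ absolute.
\end{theorem}

\begin{proof}
If $H$ is infinite, the Lie algebra $\mathfrak{h}$ of the reduced group $H$ is a proper nonzero subspace of $\g(\overline{K})$. We push $\mu$ forward by $gH\mapsto\Ad(g)\mathfrak{h}$. If $H$ is finite, we lift $\mu$ to $G(\overline{K})$, uniformly on each coset, and push it forward by $g\mapsto\Ad(g)U_{0}$, where $U_{0}$ is any line. In either case we obtain a finitely supported measure on proper nonzero subspaces, and the quantities $\|b\mu-\mu\|_{1}$ do not increase.

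The set $B$ and the subspaces in the support are defined over a finitely generated field $F_{1}\subseteq\overline{K}$. If $K$ is a totally real number field, then $B$ is admissible over $F=KF_{1}$. Otherwise, complete a transcendental trace $t$ to a transcendence basis $t,t_{2},\ldots,t_{n}$ of $F_{1}$. Let $\kk\subseteq\overline{K}$ be the algebraic closure of the field generated by $t_{2},\ldots,t_{n}$. Then $F=\kk F_{1}$ is finite over $\kk(t)$, and $B$ is admissible over $F$. Theorem~\ref{th:measure} now gives the first assertion.

For the second, take $\mu$ uniform on $X$, so that $\|b\mu-\mu\|_{1}=2|bX\setminus X|/|X|$.
\end{proof}

We shall use the following form of B\'ezout's theorem; see~\cite{Hei83} or~\cite[Rem.~3.4]{BDH}. A subvariety of $\mathbb{A}^{n}$ cut out by any number of polynomials of degree at most $E$ has at most $E^{n}$ irreducible components. Note that $G\subseteq\mathbb{A}^{N^{2}}$ is cut out in degree at most $N$.

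\subsection{Proof of Main Theorem}
Since $\langle A\rangle$ is Zariski dense, Lemma~\ref{le:spanning} gives a spanning set $B\subseteq A^{2d^{4}}$.

In case (ii), some element of $\langle A\rangle$ has a trace that is transcendental over $\mathbb{F}_{p}$. Otherwise, by Lemma~\ref{le:spanning}, all traces would lie in one finite field. As $g$ is determined by the numbers $\tr(gb)$ for $b\in B$, the group $\langle A\rangle$ would then be finite. So, in cases (ii) and (iii), Lemma~\ref{le:spanning} provides an element of $BAB$ with transcendental trace. We add it to $B$, together with its inverse.

In all cases, $B\subseteq A^{4d^{4}+1}$ satisfies the hypotheses of Theorem~\ref{th:growth}. By the triangle inequality,
\begin{equation}\label{eq:final}
\max_{a\in A}\|a\mu-\mu\|_{1}\gtrsim1
\end{equation}
for every finitely supported probability measure $\mu$ on $G(\overline{K})/H$. Recall that $d\leq(2r)^{2}$.

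For (a), we may assume by density that $\psi$ is finitely supported. We apply~\eqref{eq:final} to $\mu=|\psi|^{2}$, noting that $\|a\mu-\mu\|_{1}\leq2\|a\psi-\psi\|$ by Cauchy--Schwarz. For (b), we apply~\eqref{eq:final} to the uniform measure on $X$.

It remains to prove (c). Let $P$ be a polynomial of degree at most $D$ that vanishes on $W$ and not on $G$. Suppose that $P$ vanishes on $A^{dk}$ for some integer $k\geq1$. For $0\leq j\leq d$, let
\[
Z_{j}=\{x\in G(\overline{K}):P(gx)=0\text{ for all }g\in A^{jk}\}.
\]
Then $Z_{0}\supseteq Z_{1}\supseteq\cdots\supseteq Z_{d}\ni e$, and $\dim Z_{0}\leq d-1$ because $G$ is irreducible. Hence $\dim Z_{j}=\dim Z_{j+1}$ for some $j<d$.

Let $Y$ be an irreducible component of $Z_{j+1}$ of top dimension. For every $g\in A^{k}$ we have $gY\subseteq Z_{j}$, so $gY$ is an irreducible component of $Z_{j}$. There are at most $(DN)^{N^{2}}$ such components. The stabilizer $H=\{g:gY=Y\}$ is a proper closed subgroup, and so (b) gives
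\[
\bigl(1+(2r)^{-C}\bigr)^{k}\leq|A^{k}H/H|\leq(DN)^{N^{2}}.
\]
Therefore $k\lesssim\log(2D)$. After enlarging $C$, this proves (c) and completes the proof of the Main Theorem. \qed

\subsection{Finite fields}

\begin{proof}[Proof of Corollary~\ref{co:finite}]
Put $L=4d^{4}+1$. If $1\leq k<L$, the bound follows from $|A^{k}|\geq2$ for $C$ large. So assume that $k\geq L$, and put $k'=\lfloor k/L\rfloor$.

On a root subgroup, $\tau$ is a polynomial of degree at most $4$ in the parameter, and $q\geq11$. The span of $\tau(G(\mathbb{F}_{q}))$ is thus an algebra containing the images of all root subgroups over $\overline{\mathbb{F}}_{p}$. These subgroups generate $G$, so Lemma~\ref{le:spanning} applies to $A$.

The traces of $G(\mathbb{F}_{q})$ include the numbers $t+t^{-1}+N-2$ with $t\in\mathbb{F}_{q}^{\times}$. There are more than $\sqrt{q}$ of these, so they generate $\mathbb{F}_{q}$. By Lemma~\ref{le:spanning}, we obtain a spanning set $B=\{b_{1},\ldots,b_{n}\}\subseteq A^{L}$ such that the degree of $\tr b_{1}$ over $\mathbb{F}_{p}$ is a multiple of $f^{*}$.

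Let $\mathcal{V}\subseteq G^{n}$ be the variety of tuples that satisfy every equality, between two products of at most $k$ entries, that is satisfied by $(b_{1},\ldots,b_{n})$. Empty products are allowed. This variety is defined over $\mathbb{F}_{p}$ by polynomials of degree at most $\max(k,N)\leq k^{N}$. It therefore has at most $k^{nN^{3}}\leq k^{10d^{7}}$ irreducible components over $\overline{\mathbb{F}}_{p}$. If $C$ is large enough, this number is less than $f^{*}$.

Let $\mathcal{V}_{0}$ be a component through $(b_{1},\ldots,b_{n})$. If the trace of the first entry were constant on $\mathcal{V}_{0}$, the Frobenius conjugates of $\mathcal{V}_{0}$ would give at least $f^{*}$ distinct components. So it is not constant.

Let $B'\subseteq G(\overline{\mathbb{F}}_{p}(\mathcal{V}_{0}))$ be the set of entries of the generic point of $\mathcal{V}_{0}$. The defining equalities give $e\in B'=B'^{-1}$, and the spanning condition is open, so $B'$ is spanning. It contains an element with transcendental trace. Every coincidence between products of $k'$ elements of $B$ also holds for $B'$. By Theorem~\ref{th:growth},
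\[
|A^{k}|\geq|B^{k'}|\geq|B'^{k'}|\geq(1+d^{-C'})^{k'}
\]
with $C'$ absolute. Since $k'\geq k/(2L)$, the corollary follows.
\end{proof}

\end{document}
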